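\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\def\corr#1{\left\langle #1 \right\rangle}

\begin{document}

\title[Monotone six-manifolds and quantum cohomology]
{Monotone symplectic six-manifolds and quantum cohomology:
the case of divisible first Chern class}
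\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic manifold is \emph{monotone} if its first Chern class is a
positive multiple of the symplectic class. It is not known whether a monotone
six-manifold must have the topology of a Fano threefold. We consider monotone
six-manifolds of index $r\ge 2$ whose point class has non-zero square in quantum
cohomology, and prove Mukai's inequality $b_2(r-1)\le 3$ for them. Outside the
case $(r,b_2)=(2,1)$, we show that such a manifold is simply connected and has
the rational cohomology ring and the Chern classes of one of five Fano
threefolds. No symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}
Let $(Z,\omega)$ be a closed connected symplectic manifold. We call $Z$
\emph{monotone} if $c_1(Z)$ is a positive multiple of $[\omega]$ in real
cohomology. Its \emph{index} $r$ is the largest integer dividing $c_1(Z)$ in
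$H^2(Z,\Z)/\mathrm{torsion}$. Smooth Fano varieties are the basic examples.
Every monotone four-manifold is diffeomorphic to a del Pezzo surface
\cite{Ohta-Ono}, whereas Fine and Panov \cite{FP:hyperbolic} exhibited monotone
twelve-manifolds with infinite fundamental group. They asked whether every
monotone six-manifold comes from a Fano threefold
\cite{FP:hyperbolic, FP:circle}.

For a Fano threefold, the classification begins with the index. One has $r\le 4$,
and the cases $r=4$ and $r=3$ are $\PP^3$ and the quadric $Q^3$
\cite{Kobayashi-Ochiai}. If $r=2$ and $b_2\ge 2$, there are three possibilities
by the work of Fujita and Iskovskikh (see \cite{IP}). Thus we have the following
list, where $\Fl_3$ is the variety of complete flags in $\C^3$:
\begin{equation}
\label{eq:list}
\begin{array}{c|ccccc}
X & \PP^3 & Q^3 & \Fl_3 & \Bl_{\pt}\PP^3 & (\PP^1)^3 \\ \hline
(r,b_2) & (4,1) & (3,1) & (2,2) & (2,2) & (2,3) \\
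c_1^3 & 64 & 54 & 48 & 56 & 48
\end{array}
\end{equation}
The proofs use linear systems and vanishing theorems, which are not available on
a symplectic manifold. In this paper we recover the list from Gromov--Witten
theory.

Let $p\in H^6(Z)$ be the class of a point and let $\star$ be the small quantum
product. The condition $p\star p\neq 0$ says that some genus-zero invariant
$\corr{p,p,a}$ is non-zero. It is a strong form of symplectic rational
connectedness, and it holds for all the varieties in \eqref{eq:list}.

\begin{theorem}[see Theorems \ref{thm:ring}, \ref{thm:comparison} and
Corollary \ref{cor:topology}]
\label{thm:main}
Let $Z$ be a monotone symplectic six-manifold of index $r\ge 2$ such that
$p\star p\neq 0$. Then $b_2(Z)(r-1)\le 3$. If $(r,b_2(Z))\neq (2,1)$, there is a
Fano threefold $X$ in \eqref{eq:list} for which the following hold.
\begin{enumerate}
\item[(a)] There is an isomorphism of graded rings $H^*(Z,\Q)\cong H^*(X,\Q)$
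which preserves the fundamental class and the Chern classes.
\item[(b)] This isomorphism identifies the Gromov--Witten classes of $Z$ and $X$
in all genera, up to a rescaling of the Novikov variables.
\item[(c)] $Z$ is simply connected.
\end{enumerate}
In particular, if $r\ge 3$ and $H_*(Z,\Z)$ is torsion-free, then $Z$ is
diffeomorphic to $\PP^3$ or $Q^3$.
\end{theorem}

This is a partial answer to the question of Fine and Panov. We do not treat
index one or the case $(r,b_2)=(2,1)$, and we do not know whether the hypothesis
$p\star p\neq 0$ can be removed.

Earlier results comparing the Betti and Chern numbers of monotone manifolds with
those of Fano varieties use a Hamiltonian group action; see Godinho--von
Heymann--Sabatini \cite{GHS}, Lindsay--Panov \cite{Lindsay-Panov},
Sabatini--Sepe \cite{Sabatini-Sepe} and Konstantis--Sabatini--Zoller \cite{KSZ}.
The closest result without symmetry that we know is due to Pieloch
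\cite{Pieloch}. He showed that a non-zero invariant with two point insertions
forces the fundamental group to be finite, and forces $b_2=1$ if its curve class
is holomorphically indecomposable. We use his finiteness theorem in part (c).
The associativity equations were used to compute the quantum cohomology of given
Fano threefolds by Bayer--Manin \cite{Bayer-Manin} and Ciolli \cite{Ciolli}.
Here the cohomology ring is one of the unknowns.

The proof has two steps.
\begin{itemize}
\item Associativity determines the even quantum cohomology ring up to scaling.
It does not determine the volume. Moreover it has a sixth solution, the
quantum cohomology of $\PP^1\times(\PP^1\times\PP^1)$ with the two rulings of the
second factor identified, which belongs to no Fano threefold.
\item All six solutions are semisimple, so Teleman's theorem \cite{Teleman}
determines the higher-genus invariants. We compare the answer with the
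contribution of constant maps in genus one and two. For the first five solutions
this fixes the volume and the Chern classes. For the sixth it contradicts the
integrality of the Todd genus.
\end{itemize}

We fix notation in \S\ref{sec:prelim}. The two steps are carried out in
\S\ref{sec:ring} and \S\ref{sec:genus}. In \S\ref{sec:conjecture} we state a
conjecture for the case $(r,b_2)=(2,1)$.

\section{Preliminaries}
\label{sec:prelim}
Throughout the paper $Z$ is a monotone six-manifold of index $r\ge 2$.
Cohomology has rational coefficients, extended to $\C$ when the Novikov variables
are given numerical values. We write $\deg a=k$ for a class $a$ of cohomological
degree $2k$.

\subsection{Gromov--Witten invariants}
Set $\Gamma=H_2(Z,\Z)/\mathrm{torsion}$. For $\beta\in\Gamma$ and $2g-2+n>0$ we
have the Gromov--Witten classes
\[
\Omega^Z_{g,n,\beta}\colon H^*(Z)^{\otimes n}\longrightarrow H^*(\Mbar_{g,n}),
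\]
summed over all integral classes lifting $\beta$. They satisfy the axioms of
Kontsevich and Manin \cite{KM}; see \cite{Fukaya-Ono, Hirschi}. The integral of
$\Omega^Z_{g,n,\beta}(a_1,\dots,a_n)$ is denoted by
$\corr{a_1,\dots,a_n}_{g,\beta}$. It vanishes unless
$\sum_i(\deg a_i-1)=c_1(\beta)$. By monotonicity a class $\beta\ne0$ contributes
only if $c_1(\beta)>0$, and by Gromov compactness only finitely many classes
contribute for each value of $c_1(\beta)$.

The contribution of constant maps is given by the Euler class of
$\mathbb{E}^\vee\boxtimes TZ$ on $\Mbar_{g,n}\times Z$, where $\mathbb{E}$ is the
Hodge bundle. In particular, for $u\in H^2(Z)$ we have \cite{GP}:
\begin{equation}
\label{eq:constant}
\corr{u}_{1,0}=-\frac1{24}\int_Z u\,c_2,\qquad
\corr{\ }_{2,0}=\frac1{5760}\int_Z(c_3-c_1c_2).
\end{equation}

\subsection{Quantum cohomology}
Let $\Lambda=\Q[\Gamma]$ be the group ring, with monomials $q^\beta$. The small
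quantum product on $H^*(Z)\otimes\Lambda$ is defined by
$\int_Z(a\star b)c=\sum_\beta\corr{a,b,c}_{0,\beta}q^\beta$. It is associative
and supercommutative. Juxtaposition denotes the cup product.

Set $V=H^2(Z)$ and identify $H^4(Z)$ and $\Gamma\otimes\Q$ with $V^*$ by
Poincar\'e duality. For $\beta\in V^*$ we write $\beta^\perp\subset V$ for its
kernel. By the divisor axiom there are numbers $f_\beta,g_\beta$, vectors
$e_\beta\in V$ and symmetric bilinear forms $B_\beta$ on $V^*$ such that, for
$u,v\in V$ and $\gamma,\gamma'\in V^*$,
\begin{align*}
\corr{u,v,p}_{0,\beta}&=\beta(u)\beta(v)f_\beta, &
\corr{u,\gamma,\gamma'}_{0,\beta}&=\beta(u)B_\beta(\gamma,\gamma')
&& (c_1(\beta)=2),\\
\corr{u,\gamma,p}_{0,\beta}&=\beta(u)\gamma(e_\beta) &&&& (c_1(\beta)=3),\\
\corr{u,p,p}_{0,\beta}&=\beta(u)g_\beta &&&& (c_1(\beta)=4).
\end{align*}
We also regard $B_\beta$ as a map $V^*\to V$. No class has $c_1(\beta)=1$, so
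\begin{equation}
\label{eq:product}
\begin{aligned}
u\star v&=uv+\sum_{c_1(\beta)=2}\beta(u)\beta(v)f_\beta\,q^\beta,\\
u\star\gamma&=\gamma(u)p+\sum_{c_1(\beta)=2}\beta(u)B_\beta(\gamma)\,q^\beta
+\sum_{c_1(\beta)=3}\beta(u)\gamma(e_\beta)\,q^\beta,\\
u\star p&=\sum_{c_1(\beta)=2}\beta(u)f_\beta\,\beta\,q^\beta
+\sum_{c_1(\beta)=3}\beta(u)e_\beta\,q^\beta
+\sum_{c_1(\beta)=4}\beta(u)g_\beta\,q^\beta.
\end{aligned}
\end{equation}
The cubic form $C(u)=\int_Z u^3$ on $V$ is non-zero because $\int_Z\omega^3>0$.
We do not assume that $Z$ has the hard Lefschetz property.

\subsection{Cohomological field theories}
\label{subsec:cohft}
Let $H$ be a finite-dimensional complex vector space with a non-degenerate
symmetric pairing $\eta$ and an element $1$. A \emph{cohomological field theory}
(CohFT) is a collection of equivariant maps
$\Omega_{g,n}\colon H^{\otimes n}\to H^*(\Mbar_{g,n})$ which satisfy the two
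gluing axioms with respect to $\eta$, together with
\[
\Omega_{0,3}(a,b,1)=\eta(a,b),\qquad
\Omega_{g,n+1}(a_1,\dots,a_n,1)=\pi^*\Omega_{g,n}(a_1,\dots,a_n).
\]
Here $\pi$ forgets the last marked point. The tensor $\Omega_{0,3}$ defines a
product on $H$. Suppose that $H$ is graded. The theory is \emph{homogeneous} of
dimension $d$ with Euler element $\xi\in H$ if
\[
\deg\Omega_{g,n}(a_1,\dots,a_n)+\pi_*\Omega_{g,n+1}(a_1,\dots,a_n,\xi)
=\Bigl(d(g-1)+\sum_i\deg a_i\Bigr)\Omega_{g,n}(a_1,\dots,a_n),
\]
where $\deg$ on the left acts on $H^{2k}(\Mbar_{g,n})$ as multiplication by $k$.
If $H^{\rm odd}(Z)=0$ and $q\in\Hom(\Gamma,\C^\times)$, then the finite sums
$\Omega^Z_{g,n}(q)=\sum_\beta q^\beta\Omega^Z_{g,n,\beta}$ form a homogeneous
CohFT with $d=3$ and $\xi=c_1(Z)$.

We use two operations, both of which preserve the axioms by direct substitution.
\begin{itemize}
\item For $N\neq0$, the classes $N^{1-g}\Omega_{g,n}$ form a homogeneous CohFT on
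$(H,N\eta)$ with the same product, dimension and Euler element.
\item The cup products $\Omega'_{g,n}\Omega''_{g,n}$ form a homogeneous CohFT on
$H'\otimes H''$, of dimension $d'+d''$ and with Euler element
$\xi'\otimes1+1\otimes\xi''$.
\end{itemize}

\section{Associativity and the quantum cohomology ring}
\label{sec:ring}
In this section we solve the associativity equations for \eqref{eq:product}. The
result is Theorem \ref{thm:ring}. Only genus-zero invariants are used.

\subsection{Six models}
\label{subsec:models}
A \emph{model} $X$ consists of a graded ring $H^*(X)$ with an integral $\int_X$, a
class $c_1(X)$, a lattice $\Gamma_X$ of curve classes, and a quantum product over
$\Q[\Gamma_X]$. Five models are given by the varieties in \eqref{eq:list}.

The sixth model is denoted by $Y$. Let $A\subset H^*(\PP^1\times\PP^1)$ be the
subring invariant under the exchange of the factors. It has basis $1,h,h^2$, where
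$h$ is the sum of the two rulings. When the two Novikov variables are identified,
$A$ is closed under the quantum product. Let $x\in H^2(\PP^1)$ be the point class.
We set $H^*(Y)=H^*(\PP^1)\otimes A$ and $c_1(Y)=2x+2h$, and let $\Gamma_Y$ have the
basis dual to $x,h$.

The quantum cohomology rings have the following presentations
\cite{Batyrev, Beauville, Givental-Kim}. In this table all products are quantum
products, and $H$, $E$ are the hyperplane class and the exceptional divisor.
\[
\begin{array}{c|l}
\PP^3 & h^4=q\\
Q^3 & h^4=4qh\\
\Fl_3 & u_1^2-u_1u_2+u_2^2=q_1+q_2,\quad u_1u_2(u_2-u_1)=q_2u_1-q_1u_2\\
\Bl_{\pt}\PP^3 & HE=q_1,\quad (H-E)^3=q_2E\\
(\PP^1)^3 & u_i^2=q_i\quad(i=1,2,3)\\
Y & x^2=q_1,\quad h^3=4q_2h
\end{array}
\]
When all Novikov variables equal one, these systems have $4,4,6,6,8,6$ distinct
solutions respectively. For $\Fl_3$ the solutions are $u_1=u_2=\pm\sqrt2$ and the
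four points with $u_1u_2=1$, $u_1^2+u_2^2=3$. For $\Bl_{\pt}\PP^3$ they are given by
$w^6+w^4=1$, where $w=H-E$. Hence each model is semisimple on a non-empty Zariski
open subset of $\Hom(\Gamma_X,\C^\times)$.

\subsection{Classification of quantum cohomology}

\begin{theorem}
\label{thm:ring}
Suppose that $p\star p\neq0$ and $(r,b_2(Z))\neq(2,1)$. Then there are a model $X$,
an isomorphism of graded rings $\varphi\colon H^{\ev}(Z)\to H^*(X)$, a number
$N\in\Q^\times$ and a homomorphism $\chi\colon\Gamma_X\to\Q^\times$ such that:
\begin{enumerate}
\item $\int_Z a=N\int_X\varphi(a)$ and $\varphi(c_1(Z))=c_1(X)$;
\item the dual of $\varphi|_V$ maps $\Gamma_X$ into $\Gamma$;
\item $\varphi$ intertwines the quantum products when the monomial $q^\beta$ of $X$
is replaced with $\chi(\beta)q^\beta\in\Lambda$.
\end{enumerate}
The pair $(r,b_2(Z))$ is the one in \eqref{eq:list}, and is $(2,2)$ if $X=Y$.
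\end{theorem}

\subsection{The associativity equations}
We begin with a criterion that discards degenerate solutions.

\begin{lemma}
\label{lem:criterion}
Let $U\subset V$ be a non-zero subspace with $U\star p=0$. Suppose that
$u\star\gamma-\gamma(u)p\in U\otimes\Lambda$ for all $u\in U$ and $\gamma\in V^*$.
Then $p\star p=0$.
\end{lemma}
\begin{proof}
Choosing $\gamma(u)=1$, we see that $p$ lies in the ideal generated by $U$. This
ideal annihilates $p$.
\end{proof}

Set $L=\{\beta\in\Gamma: c_1(\beta)=2,\ f_\beta\neq0\}$. Distinct classes with the
same non-zero value of $c_1$ are not proportional; this will be used repeatedly.

\begin{lemma}
\label{lem:wdvv}
Suppose that $r$ is even. If $c_1(\beta)=2$, $u\in\beta^\perp$, $w\in V$ and
$\gamma\in V^*$, then
\begin{equation}
\label{eq:linear}
B_\beta(uw)=f_\beta\,\beta(w)\,u,\qquad u\,B_\beta(\gamma)=f_\beta\,\gamma(u)\,\beta.
\end{equation}
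If $c_1(\delta)=4$ and $\gamma\in V^*$, then in $\bigwedge^2V^*$ we have
\begin{equation}
\label{eq:quadratic}
\delta\wedge\Bigl(g_\delta\,\gamma-\sum_{\alpha\in L}f_\alpha
B_{\delta-\alpha}(\alpha,\gamma)\,\alpha\Bigr)=0.
\end{equation}
\end{lemma}
\begin{proof}
The coefficient of $q^\beta$ in $u\star(v\star w)$ is
$\beta(u)B_\beta(vw)+f_\beta\beta(v)\beta(w)u$, and it is symmetric in $u,v$. Taking
$\beta(u)=0$ and $\beta(v)=1$ gives the first identity in \eqref{eq:linear}. The
second follows by pairing the first with $\gamma$ and using the symmetry of
$B_\beta$. The coefficient of $q^\delta$ in $u\star(v\star\gamma)$ is
\[
g_\delta\,\delta(u)\gamma(v)+\sum_{\alpha\in L}f_\alpha
B_{\delta-\alpha}(\alpha,\gamma)\,\alpha(u)\,(\delta-\alpha)(v).
\]
Its antisymmetric part vanishes. Since
$\alpha\wedge(\delta-\alpha)=-\delta\wedge\alpha$, this is \eqref{eq:quadratic}.
\end{proof}

\begin{lemma}
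\label{lem:cubic}
Suppose that $r$ is even and $b_2(Z)\ge2$.
\begin{enumerate}
\item Every $\alpha\in L$ divides the cubic form $C$.
\item If $L\neq\emptyset$, no non-zero $w\in V$ satisfies $wV=0$.
\item If $c_1(\beta)=2$ and $\beta\notin L$, the image of $B_\beta$ is annihilated
by $\beta^\perp$ under the cup product.
\item If $\beta\in L$ and $\beta^\perp V$ spans $V^*$, then $B_\beta$ is determined
by $f_\beta$ and $C$.
\item The numbers $g_\delta$ are determined by the $f_\beta$ and the $B_\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\alpha\in L$ and $h\in V$ with $\alpha(h)=1$. For $u\in\alpha^\perp$, the first
identity in \eqref{eq:linear} gives $u=B_\alpha(uh)/f_\alpha$. The second then shows
that $u^2$ is a multiple of $\alpha$. Hence $C(u)=0$, which proves (1).

Suppose that $wV=0$. The first identity, applied with a non-zero
$u\in\alpha^\perp$, gives $\alpha(w)=0$. Therefore $w=B_\alpha(wh)/f_\alpha=0$, which
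proves (2). Parts (3) and (4) are immediate from \eqref{eq:linear}. Part (5) follows
from \eqref{eq:quadratic} with $\gamma$ not proportional to $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ring}}
We distinguish cases according to $r$, $b_2=b_2(Z)$ and $|L|$. In every case with
$p\star p\ne0$ we shall find a basis of $V^*$ consisting of classes in $\Gamma$, in
which $c_1$ is that of a model $X$ and $C$ is a multiple $N$ of the cubic form of
$X$. This gives $\varphi$ and parts (1) and (2).

We shall also see that \eqref{eq:product} is determined by $C$ and by one non-zero
coefficient for each basis class. Part (3) then follows. Indeed, the product of $X$,
transported by $\varphi$ and rescaled by any $\chi$, is an associative product of the
form \eqref{eq:product} belonging to the same case. We choose $\chi$ so that the
distinguished coefficients agree. The two multiplications by $V$ are then equal,
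and $V$ generates the ring.

\medskip\noindent
\emph{Case 1: $r\ge3$.}
If all the quantum corrections in \eqref{eq:product} vanish, then $p\star p=0$ by
Lemma \ref{lem:criterion} with $U=V$. So $r=4$ and some $g_\delta\neq0$, or $r=3$ and
some $e_\beta\neq0$.

If $r=4$, then $L=\emptyset$, and \eqref{eq:quadratic} gives $\delta\wedge\gamma=0$
for all $\gamma$. Thus $b_2=1$. The only coefficient is $g_\delta$, and $X=\PP^3$.

Let $r=3$. The coefficients of $q^\beta$ in $u\star(v\star w)$ and
$u\star(v\star\gamma)$ are
\[
\beta(u)\int_Z vw\,e_\beta,\qquad
\gamma(v)\beta(u)e_\beta+\beta(v)\gamma(e_\beta)u .
\]
Their symmetry in $u,v$ shows that $ve_\beta=0$ and
$\gamma(v)e_\beta=\gamma(e_\beta)v$ for all $v\in\beta^\perp$ and $\gamma\in V^*$.
Suppose that $b_2\ge2$. If $e_\beta\ne0$, it follows that $\beta^\perp=\Q e_\beta$ and
$e_\beta^2=0$, so that $\beta^2$ divides $C$. There is therefore only one such class
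$\beta$, and Lemma \ref{lem:criterion} with $U=\beta^\perp$ gives $p\star p=0$. Hence
$b_2=1$. The only coefficient is $e_\beta$, and $X=Q^3$.

\medskip
In the remaining cases $r=2$ and $b_2\ge2$. If $L=\emptyset$, then all $g_\delta$
vanish by \eqref{eq:quadratic}, and Lemma \ref{lem:criterion} applies with $U=V$.
So $L\neq\emptyset$.

\medskip\noindent
\emph{Case 2: $L=\{\alpha\}$.}
For $\beta\neq\alpha$ with $c_1(\beta)=2$, equation \eqref{eq:quadratic} with
$\delta=\gamma$ taken to be $\alpha+\beta$ gives
\begin{equation}
\label{eq:one_class}
B_\beta(\alpha,\alpha+\beta)=0.
\end{equation}
Suppose that all $g_\delta$ vanish. Then \eqref{eq:quadratic} gives
$B_\beta(\alpha,\gamma)=0$ for all $\gamma$ and all $\beta\neq\alpha$. Thus these
$B_\beta$ take values in $\alpha^\perp$, and Lemma \ref{lem:criterion} applies with
$U=\alpha^\perp$.

So we may choose $\delta$ with $g_\delta\neq0$. By \eqref{eq:quadratic}, the classes
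$\delta$ and $\alpha$ span $V^*$, and hence $b_2=2$. Put $\beta=\delta-\alpha$. Taking
$\gamma=\alpha$ in \eqref{eq:quadratic}, we find
$B_\beta(\alpha,\alpha)=g_\delta/f_\alpha\neq0$. Define $H\in V$ by $\alpha(H)=1$ and
$\beta(H)=0$. By Lemma \ref{lem:cubic}(2),(3), the image of $B_\beta$ is a line
annihilated by $H$. We can therefore write
\[
B_\beta=b\,E\otimes E,\qquad b\neq0,\qquad \alpha(E)=1,\qquad HE=0.
\]
Equation \eqref{eq:one_class} gives $\beta(E)=-1$. Since $\alpha(H-E)=0$, Lemma
\ref{lem:cubic}(1) gives $H^3=E^3$. This is the cohomology ring of $\Bl_{\pt}\PP^3$,
and $c_1=4H-2E$.

The non-zero elements of $V$ that annihilate a non-zero element of $V$ are the
multiples of $H$ and of $E$. If $\beta'\ne\alpha,\beta$ and $B_{\beta'}\neq0$, then
Lemma \ref{lem:cubic}(3) shows that $\beta'(E)=0$ and $B_{\beta'}=b'H\otimes H$. In
this case $\beta'=\delta/2$, and \eqref{eq:one_class} reads $3b'/2=0$, a contradiction.
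By Lemma \ref{lem:cubic}(4),(5), the product is determined by $C$, $f_\alpha$ and $b$.
Hence $X=\Bl_{\pt}\PP^3$.

\medskip
From now on $L$ contains two distinct classes $\beta_1,\beta_2$. We abbreviate
$f_{\beta_i}$, $B_{\beta_i}$ to $f_i$, $B_i$. By Lemma \ref{lem:cubic}(1) we have
$C=\beta_1\beta_2\ell$ for a linear form $\ell$. By Lemma \ref{lem:cubic}(2) the three
factors span $V^*$, so $b_2\le3$.

\medskip\noindent
\emph{Case 3: $|L|\ge2$ and $b_2=3$.}
Let $u_1,u_2,u_3$ be the basis dual to $\beta_1,\beta_2,\ell$. Then $u_i^2=0$, and we
have the cohomology ring of $(\PP^1)^3$. Multiplication $V\to V^*$ by any non-zero
element of $V$ has rank at least two. Therefore $B_\beta=0$ for $\beta\notin L$ by
Lemma \ref{lem:cubic}(3).

The elements of $L$ are proportional to distinct factors of $C$, so they are
linearly independent. For a given $\delta$, the class $\delta$ and the classes
$\alpha$ contributing to \eqref{eq:quadratic} thus lie in a plane. Taking $\gamma$
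outside this plane, we get $g_\delta=0$. If $|L|=2$, then Lemma \ref{lem:criterion}
applies with $U=\Q u_3$. So $|L|=3$. By Lemma \ref{lem:cubic}(4) the product is
determined by $C$ and the three numbers $f_\beta$, and $X=(\PP^1)^3$.

\medskip\noindent
\emph{Case 4: $|L|\ge2$ and $b_2=2$.}
Let $u_1,u_2$ be the basis dual to $\beta_1,\beta_2$. Then $c_1=2u_1+2u_2$ and
$u_1^3=u_2^3=0$. With $t=\int_Zu_1^2u_2$ and $s=\int_Zu_1u_2^2$ we have
\[
u_1^2=t\beta_2,\qquad u_1u_2=t\beta_1+s\beta_2,\qquad u_2^2=s\beta_1.
\]
We may assume that $s\neq0$. Multiplication $V\to V^*$ by $xu_1+yu_2$ has determinant
$-(t^2x^2+stxy+s^2y^2)$. So if a non-zero element of $V$ annihilates a non-zero
element of $V$, then $t=0$ and both lie in $\Q u_1=\beta_2^\perp$. Lemma
\ref{lem:cubic}(3) now gives $B_\beta=0$ for $\beta\notin L$.

Apply \eqref{eq:quadratic} with $\gamma=\delta=\beta_1+\beta_2$. As $|L|\le3$, a third
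element $\alpha$ of $L$ can have $\delta-\alpha\in L$ only if $\alpha=\delta/2$, and
then $\delta\wedge\alpha=0$. We obtain $f_1B_2(\beta_1,\delta)=f_2B_1(\beta_2,\delta)$.
Equation \eqref{eq:linear} gives $B_1=(f_1/s)\,u_2\otimes u_2$, and hence
\begin{equation}
\label{eq:two_classes}
B_2(\beta_1,\beta_1+\beta_2)=f_2/s.
\end{equation}

Suppose that $t\neq0$. Then $B_2=(f_2/t)\,u_1\otimes u_1$, and \eqref{eq:two_classes}
gives $t=s$. So $C$ is proportional to $\beta_1\beta_2(\beta_1+\beta_2)$, and a third
element of $L$ would be $\beta_3=(\beta_1+\beta_2)/2$. The same argument for the pair
$\beta_1,\beta_3$ would give $\beta_2=(\beta_1+\beta_3)/2$, which is impossible. Thus
$L=\{\beta_1,\beta_2\}$. The product is determined by $C,f_1,f_2$, and $X=\Fl_3$.

Suppose that $t=0$. Then $C$ is proportional to $\beta_1\beta_2^2$, so
$L=\{\beta_1,\beta_2\}$. Equation \eqref{eq:linear} gives $B_2(\beta_2)=f_2u_1/s$, and
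\eqref{eq:two_classes} gives $B_2(\beta_1,\beta_1)=0$. Again the product is determined
by $C,f_1,f_2$. We have $X=Y$, with $\varphi(u_1)=x$ and $\varphi(u_2)=h$. This completes
the proof of Theorem \ref{thm:ring}.

\section{Higher genus and Chern classes}
\label{sec:genus}
In this section we keep the hypotheses and the notation of Theorem \ref{thm:ring}. We
show that $X\neq Y$ and $N=1$, and deduce Theorem \ref{thm:main}.

\subsection{A theorem of Teleman}
The following reconstruction theorem was proved by Teleman, confirming a conjecture
of Givental \cite{Givental}. A \emph{genus-zero theory} is defined as in
\S\ref{subsec:cohft}, but with $g=0$ only. It is the same as a formal germ of a
Frobenius manifold.

\begin{theorem}[{\cite[Theorem 1 and \S8]{Teleman}}]
\label{thm:Teleman}
\leavevmode
\begin{enumerate}
\item A homogeneous CohFT with semisimple product is determined by the graded vector
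space, the pairing, the product, the dimension and the Euler element.
\item A homogeneous genus-zero theory with semisimple product extends to a
homogeneous CohFT.
\end{enumerate}
\end{theorem}

The map $q\mapsto\bar q:=\chi\cdot q|_{\Gamma_X}$ from $\Hom(\Gamma,\C^\times)$ to
$\Hom(\Gamma_X,\C^\times)$ is surjective. By \S\ref{subsec:models}, the ring
$(H^{\ev}(Z),\star)$ is therefore semisimple for general $q$. It follows that
\begin{equation}
\label{eq:odd}
H^{\rm odd}(Z)=0,
\end{equation}
by an argument of Hertling, Manin and Teleman \cite{HMT}. Namely, for odd classes
$a,b$ the element $a\star b$ has square zero. It thus vanishes at a semisimple point,
and $\int_Zab=\int_Za\star b=0$.

\subsection{Comparison with a Fano threefold}

\begin{theorem}
\label{thm:comparison}
The model $X$ is one of the varieties in \eqref{eq:list}. We have $N=1$ and
$\varphi(c_i(Z))=c_i(X)$ for $i=1,2,3$. Under the identification $\varphi$,
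\[
\Omega^Z_{g,n,\beta}=
\begin{cases}
\chi(\beta)\,\Omega^X_{g,n,\beta} & \beta\in\Gamma_X,\\
0 & \beta\notin\Gamma_X.
\end{cases}
\]
\end{theorem}
\begin{proof}
The case $X=Y$ is excluded by Proposition \ref{prop:no_Y} below. For general $q$,
Theorem \ref{thm:Teleman}(1) gives
\[
\Omega^Z_{g,n}(q)=N^{1-g}\,\Omega^X_{g,n}(\bar q).
\]
Both sides are Laurent polynomials in $q$, so their coefficients agree. We compare
the constant terms using \eqref{eq:constant}. In genus one we obtain
\begin{equation}
\label{eq:c2}
\int_Zu\,c_2(Z)=\int_X\varphi(u)\,c_2(X)\qquad(u\in V).
\end{equation}
With $u=c_1(Z)$ this gives $\int_Zc_1c_2=24$. By \eqref{eq:odd}, the manifolds $Z$ and
$X$ have the same Euler number $m\le8$. Genus two now gives $m-24=N^{-1}(m-24)$, so
$N=1$. Then \eqref{eq:c2} says that $\varphi(c_2(Z))=c_2(X)$, and the equality of Euler
numbers says that $\varphi(c_3(Z))=c_3(X)$.
\end{proof}

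\subsection{Exclusion of the sixth model}

\begin{proposition}
\label{prop:no_Y}
The case $X=Y$ of Theorem \ref{thm:ring} does not occur.
\end{proposition}
\begin{proof}
Suppose that $X=Y$, and let $u_1,u_2,s$ be as in Case 4. Equip $A$ with the multiple
$\eta$ of its Poincar\'e pairing for which $\eta(h,h)=s$, and fix $q_2\in\C^\times$.

Consider the genus-zero theory of $\PP^1\times\PP^1$ with both Novikov variables equal
to $q_2$. Its classes vanish if one insertion is anti-invariant and all the others
lie in $A$. Hence it restricts to a genus-zero theory on $A$, which we rescale to have
pairing $\eta$. This theory is homogeneous of dimension $2$ with Euler element $2h$,
and its algebra $\C[h]/(h^3-4q_2h)$ is semisimple. By Theorem \ref{thm:Teleman}(2) it
extends to a homogeneous CohFT $\Theta$. By Theorem \ref{thm:Teleman}(1),
\begin{equation}
\label{eq:tensor}
\Omega^Z_{g,n}(q)=\Omega^{\PP^1}_{g,n}(q_1)\,\Theta_{g,n}
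\qquad\text{whenever }\bar q=(q_1,q_2).
\end{equation}

We shall integrate \eqref{eq:tensor} only in cases where the dimension axiom leaves
no contribution of a class $\beta\ne0$ on the left. The result is then independent
of $q_1$, so we may let $q_1\to0$ on the right. In this limit only constant maps to
$\PP^1$ remain, with Euler class $(-1)^g(\lambda_g-2x\lambda_{g-1})$. Here
$\lambda_i=c_i(\mathbb{E})$.

Write $\theta(a_1,\dots,a_n)=\int_{\Mbar_{1,n}}\Theta_{1,n}(a_1,\dots,a_n)$ and
$y=\int_Zu_2c_2$. The degree-zero part of $\Theta_{1,1}(1)$ is $\dim A=3$, by the gluing
axiom. In genus one we find
\begin{align*}
\corr{u_1}_{1,0}&=-\int_{\Mbar_{1,1}}\lambda_1\Theta_{1,1}(1)=-\frac3{24}, &
\corr{u_2}_{1,0}&=2\theta(h),\\
0=\corr{1}_{1,0}&=2\theta(1), & 0=\corr{u_2,u_2}_{1,0}&=2\theta(h,h).
\end{align*}
Together with \eqref{eq:constant} this gives
\begin{equation}
\label{eq:Y_genus1}
\int_Zu_1c_2=3,\qquad \int_Zc_1c_2=6+2y,\qquad \theta(h)=-\frac y{48}.
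\end{equation}

In genus two we use Mumford's relation $10\lambda_1=\delta_0+2\delta_1$ on $\Mbar_2$
\cite{Mumford}. The classes $\delta_0$ and $\delta_1$ are one half of the push-forwards
of $[\Mbar_{1,2}]$ and $[\Mbar_{1,1}\times\Mbar_{1,1}]$. The inverse of $\eta$ is
$(1\otimes h^2+h\otimes h+h^2\otimes1)/s$, and $\theta(1,h^2)=0$ by the unit axiom.
Therefore
\[
\int_{\Mbar_2}\lambda_1\Theta_{2,0}
=\frac{2\theta(1,h^2)+\theta(h,h)}{20s}+\frac{2\theta(1)\theta(h^2)+\theta(h)^2}{10s}
=\frac{y^2}{23040\,s}.
\]
By \eqref{eq:tensor}, the invariant $\corr{\ }_{2,0}$ of $Z$ is $-2$ times this number.
On the other hand $\int_Zc_3=6$ by \eqref{eq:odd}, so \eqref{eq:constant} and
\eqref{eq:Y_genus1} give $\corr{\ }_{2,0}=-y/2880$. Hence $y^2=4sy$.

The Todd genus of an almost complex manifold is an integer, so $\int_Zc_1c_2$ is
divisible by $24$. This rules out $y=0$. If $y=4s$, then $\int_Zc_1^3=24s$ gives
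\[
3\int_Zc_1c_2=18+\int_Zc_1^3 .
\]
Since $r=2$, the number $\int_Zc_1^3$ is divisible by $8$. Reducing modulo $8$, we reach
a contradiction.
\end{proof}

\begin{remark}
The value $\int_Zc_1c_2=24$ in the last equation would give $\int_Zc_1^3=54$. These are
the Chern numbers of $\PP^1\times\PP^2$, which has index one.
\end{remark}

\subsection{Topology of $Z$}

\begin{corollary}
\label{cor:topology}
Under the hypotheses of Theorem \ref{thm:ring}, the manifold $Z$ is simply connected.
Suppose moreover that $H_*(Z,\Z)$ is torsion-free, and that $r\ge3$ or $\Gamma$ is
generated by classes with non-zero Gromov--Witten invariants. Then $Z$ is
diffeomorphic to $X$.
\end{corollary}
\begin{proof}
A closed symplectic manifold with a non-zero genus-zero invariant with two point
insertions has finite fundamental group \cite{Pieloch}. Let $\nu\colon Z'\to Z$ be the
universal cover, of degree $k$. Each genus-zero stable map to $Z$ has exactly $k$ lifts.
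Thus the moduli spaces of $Z'$, with their Kuranishi structures, form $k$-sheeted
covers of those of $Z$, and
\[
\sum_{\nu_*\beta'=\beta}\corr{\nu^*a,\nu^*b,\nu^*c}^{Z'}_{0,\beta'}
=k\corr{a,b,c}^Z_{0,\beta}.
\]
So the point class of $Z'$ has non-zero quantum square. The manifold $Z'$ is monotone,
its index is a multiple of $r$, and $b_2(Z')\ge b_2(Z)$. Theorem \ref{thm:comparison}
therefore applies to both $Z$ and $Z'$. It gives
$24=\int_{Z'}c_1c_2=k\int_Zc_1c_2=24k$, so $k=1$.

Under the additional hypotheses we have $\Gamma_X=\Gamma$. If $\Gamma$ is generated by
classes with non-zero invariants, this follows from Theorem \ref{thm:comparison}. If
$r\ge3$, both lattices are generated by the class $\beta$ with $c_1(\beta)=r$. Hence
$\varphi$ identifies the integral second cohomology groups, the cubic forms,
$w_2=c_1\bmod2$ and $p_1=c_1^2-2c_2$. Also $b_3(Z)=b_3(X)=0$. These data classify closed
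simply connected smooth six-manifolds with torsion-free homology, by the theorems of
Wall \cite{Wall} and Jupp \cite{Jupp}.
\end{proof}

The inequality $b_2(Z)(r-1)\le3$ is clear for $(r,b_2)=(2,1)$, and follows from
Theorem \ref{thm:ring} otherwise. The other statements of Theorem \ref{thm:main} are
contained in \eqref{eq:odd}, Theorem \ref{thm:comparison} and Corollary
\ref{cor:topology}.

\section{Conjecture for the remaining case of index two}
\label{sec:conjecture}
Suppose that $(r,b_2(Z))=(2,1)$. Write $c_1=2h$ and $d=\int_Zh^3$. Let $\ell\in\Gamma$ be
the class dual to $h$, and set $q=q^\ell$. Then \eqref{eq:product} becomes
\[
h\star h=d\,\ell+f_\ell\,q,\qquad
h\star\ell=p+B_\ell(\ell,\ell)\,qh,\qquad
h\star p=f_\ell\,q\ell+2g_{2\ell}\,q^2 .
\]
These formulas define an associative ring for all values of the three coefficients,
and the ring need not be semisimple. So neither step of our argument applies. In
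algebraic geometry this case consists of the del Pezzo threefolds of degrees $1$ to $5$
\cite{IP}.

\begin{conjecture}
Let $Z$ be a monotone symplectic six-manifold with $(r,b_2(Z))=(2,1)$ and
$p\star p\neq0$. Then $Z$ is simply connected, $1\le d\le5$, and $Z$ has the Chern numbers
of a del Pezzo threefold of degree $d$.
\end{conjecture}

\end{document}
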